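\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem*{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title{Supersingular curves and the arithmeticity of ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every two-dimensional ball quotient, arithmetic or not, carries a canonical
supersingular divisor modulo a set of primes of positive density. We show
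that this divisor detects arithmeticity. In the congruence tower, the number
of its irreducible components is proportional to the second Chern class if
the lattice is arithmetic, and is bounded if it is not.
\end{abstract}

\maketitle

Modulo an inert prime, the supersingular locus of a Picard modular surface is
a union of Fermat curves (B\"ultel--Wedhorn [5], Vollaard [24]). De Shalit and
Goren [9] proved that there are $c_2/3$ of them. Components of basic loci have
since been counted on much more general Shimura varieties [12], by means of
Rapoport--Zink uniformization. The formula of [9], however, mentions only a
Chern number, and so makes sense for any quotient of the complex $2$-ball. One
may ask whether it expresses the geometry of the ball, as Hirzebruch
proportionality does, or the arithmeticity of the lattice. We shall see that
the count of superspecial points is of the first kind, while the count of
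components is of the second, and in fact characterizes arithmetic lattices.

Let $\Gamma\subset SU(2,1)$ be a neat lattice, cocompact or not, and let $X$ be
its ball quotient. Let $K$ be the log canonical class of the toroidal
compactification, and $c_2(X)$ the Euler characteristic. The group $\Gamma$
preserves a lattice over the ring of integers of a CM field $E$, Galois over
$\QQ$ (Proposition \ref{integral}). Fixing such a lattice we get principal
congruence covers $X(N)$. We call a prime $p$ \emph{inert} if it is unramified
in $E$ and its Frobenius is complex conjugation. These primes have density
$1/[E:\QQ]$. We write $g(B)$ for the geometric genus of a curve $B$.

\begin{maintheorem}
The surface $X$ has a model over a finitely generated ring $R\subset\CC$ such
that the following hold for every homomorphism $R\to\kappa=\bar{\FF}_p$ with
$p$ inert.

(i) Only finitely many complete integral curves $B\subset X_\kappa$ satisfy
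\[
K\cdot B>6(g(B)-1).
\]
Their sum $Z$, the \emph{supersingular divisor}, satisfies $3Z\sim(p^2-1)K$.
It has exactly $(p^2-p+1)c_2(X)/3$ singular points, all of them ordinary points
of multiplicity $p+1$.

For $N$ prime to $p$, let $n(N)$ be the number of irreducible components of
the inverse image of $Z$ in $X(N)_\kappa$.

(ii) If $\Gamma$ is arithmetic, then $n(N)/c_2(X(N))$ is a positive number
independent of $N\ge3$.

(iii) If $\Gamma$ is not arithmetic, then $n(N)$ is bounded independently of
$N$.
\end{maintheorem}

All but finitely many inert primes occur as residue characteristics of $R$, and
any one of them decides whether $\Gamma$ is arithmetic. The curves in (i) are a
feature of characteristic $p$, for over $\CC$ the Schwarz lemma gives
$K\cdot B\le 3(g(B)-1)$. For Picard modular surfaces the ratio in (ii) is
$1/3$, by [9].

The main assertion is (iii). It applies to the lattices of Mostow,
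Deligne--Mostow and Deraux--Parker--Paupert (see the survey in [2]). Near each
of its points, $Z$ looks exactly as it does on a Picard surface. Nevertheless
we prove that \emph{every component of $Z$ has open adelic monodromy} (Theorem
\ref{open}), whereas in the arithmetic case this monodromy is finite. For
compact $X$ we deduce a criterion which does not mention $Z$: the lattice is
arithmetic if and only if the Picard numbers over a suitable finite field grow
linearly in an $\ell$-adic congruence tower (Corollary \ref{picard}).

Over $\CC$, arithmeticity is detected by the commensurator (Margulis), and it
is forced by the presence of infinitely many totally geodesic curves ([1], [2],
and quantitatively [13]). The second condition is not necessary, since some
arithmetic surfaces contain no such curve. In characteristic $p$, the idea that
the splitting of supersingular loci in towers reflects arithmeticity goes back
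to Ihara's work on curves [14]. Hasse invariants of non-arithmetic Fuchsian
groups are studied in [4]. We know of no earlier result on the components of the
supersingular locus of a non-arithmetic surface.

Our proof starts from the observation that supersingular curves satisfy, modulo
$p$, the differential equation of complex geodesics. It then uses two earlier
ideas. The analysis of conjugate Hodge structures along complex geodesics is
that of Hu and Zhang [13]. The principle that a differential constraint proved
over $\CC$ controls special loci in large characteristic is due to Urbanik and
Yang ([22], [23]).

\medskip

Section 1 attaches an abelian scheme to $\Gamma$. In Section 2 we construct $Z$,
prove (i), and study the differential equations along $Z$. Section 3 computes
the monodromy and proves (ii) and (iii).

\section{Background}

\subsection{Ball quotients over $\CC$}

\subsubsection{Notation}

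Let $\mathfrak X$ be the ball of negative lines in a hermitian space $\CC^3$ of
signature $(2,1)$, so that $X=\Gamma\backslash\mathfrak X$. The toroidal
compactification $\bar X$ is smooth and projective, and $D=\bar X-X$ is a
disjoint union of elliptic curves, possibly empty [17]. With $K=K_{\bar X}+D$,
the divisor $mK-D$ is ample for large $m$, and
\[
K^2=3c_2(\Omega^1_{\bar X}(\log D))=3c_2(X).
\]

\subsubsection{Integrality}

The following is known; compare [2, Section 4].

\begin{proposition}\label{integral}
There are a CM field $E\subset\CC$, Galois over $\QQ$, and a $\Gamma$-stable
projective $\cO_E$-module $\VV\subset\CC^3$ with $\VV\otimes_{\cO_E}\CC=\CC^3$.
For every $\sigma\in\mathrm{Gal}(E/\QQ)$, the local system
$\VV_\sigma=\VV\otimes_{\cO_E,\sigma}\CC$ underlies a polarizable complex
variation of Hodge structure.
\end{proposition}

\begin{proof}
By the theorems of Weil and Garland--Raghunathan,
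$H^1(\Gamma,\mathfrak{sl}_3)=0$. The standard representation and all its
conjugates are therefore cohomologically rigid. They underlie polarizable
variations of Hodge structure ([21], [16]), and their traces are integers of a
number field [10]. As every conjugate preserves a hermitian form, every complex
embedding takes $\mathrm{tr}(\gamma)$ and $\mathrm{tr}(\gamma^{-1})$ to complex
conjugate numbers. The traces thus lie in a Galois CM field. Let $E$ be a
cyclotomic extension of this field which splits the central simple algebra
spanned by $\Gamma$. Then $\cO_E[\Gamma]$ is an order in $M_3(E)$, and it
stabilizes a lattice.
\end{proof}

Let $\Gamma(N)$ be the kernel of the action on $\VV/N\VV$, and let
$X(N)=\Gamma(N)\backslash\mathfrak X$. We denote the identity of
$\mathrm{Gal}(E/\QQ)$ by $1$ and the complex conjugate of $\sigma$ by
$\bar\sigma$, so that $\VV_{\bar\sigma}\simeq\VV_\sigma^\vee$. We call $\sigma$
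\emph{definite} if the invariant hermitian form on $\VV_\sigma$ is definite.

\subsection{The abelian scheme}

\subsubsection{Construction}

For compact $X$ the next proposition is due to Langer and Simpson [15].

\begin{proposition}\label{abelian}
There is a polarized abelian scheme $f:A\to X$ with an action of $\cO_E$, on
which the Rosati involution is complex conjugation, such that
$R^1f_*\ZZ\simeq\VV$. It extends to a semi-abelian scheme over $\bar X$, whose
toric part along $D$ has $\cO_E$-rank one.
\end{proposition}

\begin{proof}
Each $\VV_\sigma$ is irreducible, so its Hodge numbers are $(3)$, $(1,2)$,
$(2,1)$ or $(1,1,1)$. We first exclude the last type.

Let $X$ be compact. By [15, Theorem 1.6], a Zariski dense representation of
type $(1,1,1)$ factors projectively through an orbicurve. This is impossible
for $\VV_\sigma$, which is projectively faithful, because $\Gamma$ has
cohomological dimension $4$.

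Let $X$ have a cusp, with stabilizer $\Delta$. The Zariski closure of $\Delta$
in $SL(\VV_\sigma)$ is a maximal unipotent subgroup $U$. The logarithm $\nu$ of
the monodromy around $D$ spans the Lie algebra of its center. Hence $\nu$ has
rank one, and its weight filtration is the flag fixed by $U$. Use Siegel
coordinates $(z,u)$ near the cusp. By Schmid's theorems [20], the limit
$F(u)=\lim_{\mathrm{Im}\,z\to\infty} e^{-z\nu}F(z,u)$ of the Hodge filtration
is holomorphic in $u\in\CC$, satisfies Griffiths transversality, and defines a
mixed Hodge structure. The three graded lines, from top to bottom, have Hodge
degrees $a,b,a-1$, and all the $F(u)$ lie in one $U$-orbit.

In type $(1,1,1)$ we would have $b=a+1$ or $b=a-2$. One of the two simple root
characters $\chi:U\to\mathbb G_a$ then corresponds to a homomorphism between
graded lines of Hodge degree $-2$. This $\chi$ kills the stabilizer of $F(0)$,
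so $\phi(u)=\chi(g)$ is well defined if $F(u)=gF(0)$ with $g\in U$.
Transversality gives $d\phi=0$. But $\phi(\delta u)=\phi(u)+\chi(\delta)$ for
$\delta\in\Delta$, and $\chi(\Delta)\neq0$. This is a contradiction.

We may now place each indefinite $\VV_\sigma$ in types $(1,0)$ and $(0,1)$. For
each definite pair $\{\sigma,\bar\sigma\}$ we give one member type $(1,0)$ and
the other type $(0,1)$. This makes $\VV$ an integral variation of weight one. It
is polarized by $\mathrm{Tr}_{E/\QQ}(\xi\psi)$, where $\psi$ is an invariant
hermitian form and $\xi\in E$ is totally imaginary with suitable signs. We thus
obtain $A$. Since the monodromy around $D$ is unipotent with $\nu$ of rank one,
the last assertion follows from [11, V.6.7].
\end{proof}

\subsubsection{The Hodge bundles}

Let $\omega_\sigma\subset H_\sigma$ be the $\sigma$-components of
$\omega_A\subset H^1_{dR}(A/X)$, canonically extended to $\bar X$. The
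polarization identifies $H_{\bar\sigma}$ with $H_\sigma^\vee$ and
$\omega_{\bar\sigma}$ with $\omega_\sigma^\perp$. In an indefinite pair
$\{\sigma,\bar\sigma\}$ exactly one member, say $\sigma$, has $\omega_\sigma$ of
rank one. For this member we put
\[
\cL_\sigma=\omega_\sigma\subset H_\sigma,\qquad
\cP_\sigma=\omega_{\bar\sigma}=\cL_\sigma^\perp\subset H_\sigma^\vee .
\]
The bundle $\cL_1$ comes from the tautological line on $\mathfrak X$.

Call $\sigma$ \emph{uniformizing} if $\VV_\sigma$ is the twist of $\VV_1$ by a
character. Such a character has order dividing $3$ and is trivial at the cusps.
For uniformizing $\sigma$ we have, over $\bar X$,
\begin{equation}\label{KS}
\cP_\sigma\otimes\cL_\sigma\simeq\Omega^1_{\bar X}(\log D),\qquad
\det\cP_\sigma\simeq\cL_\sigma,\qquad \cL_\sigma^3\simeq\cO(K).
\end{equation}
The first map is the Kodaira--Spencer map. It is an isomorphism, also along $D$,
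because the vector $(z,u,1)$ and its derivatives in $z$ and $u$ form a basis.
The second comes from the triviality of $\det H_\sigma$, and the third follows.
Comparing Chern classes gives
\begin{equation}\label{chern}
c_2(\cP_\sigma)=c_1(\cL_\sigma)^2=c_2(X)/3 .
\end{equation}

\subsubsection{The monodromy group}

Let $\bG$ be the identity component of the Zariski closure of $\Gamma$ in
$GL(\VV\otimes_\ZZ\QQ)$, a group over $\QQ$. Say that $\sigma$ and $\tau$ are
equivalent if the $\bG$-module $\VV_\tau$ is isomorphic to $\VV_\sigma$ or to
its dual. Choose a set $I$ of representatives containing $1$, in such a way that
$\omega_\sigma$ has rank one for every indefinite $\sigma\in I$. By the lemma of
Goursat--Kolchin--Ribet,
\[
\bG_\CC=\prod_{\sigma\in I}SL(\VV_\sigma).
\]
Let $J$ be the set of indefinite elements of $I-\{1\}$. The criterion of Mostow
and Vinberg [8, 12.2.8] says that
\begin{equation}\label{vinberg}
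\Gamma\text{ is arithmetic}\iff J=\emptyset .
\end{equation}

\subsection{The integral model}

Choose a finitely generated $\cO_E$-algebra $R\subset\CC$ over which all the
above data are defined. We require that $\bar X$ and $D$ be smooth and
projective over $R$, that some $mK-D$ be relatively ample, and that (\ref{KS})
hold over $R$. We also invert $6$, the discriminant of $E$ and the degree of the
polarization. The ring $R$ will be localized once more in Proposition
\ref{generate}.

Fix $R\to\kappa=\bar{\FF}_p$ with $p$ inert. The prime-to-$p$ torsion of $A$ is
tamely ramified along $D$. By specialization of the tame fundamental group, the
image of $\pi_1(X_\kappa)$ in $\prod_{\ell\ne p}GL(\VV\otimes\ZZ_\ell)$ is the
closure $\widehat\Gamma$ of $\Gamma$. Its quotient $\Gamma/\Gamma(N)$ defines
the cover $X(N)_\kappa$.

\section{The ball quotient modulo an inert prime}

\subsection{The supersingular divisor}

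\subsubsection{The $p$-divisible groups}

Each pair $\{\sigma,\bar\sigma\}$ determines a prime of $E$ above $p$, hence a
factor $\cG_\sigma$ of $A[p^\infty]$. This factor has height $6$, a principal
polarization, and an action of $\ZZ_{p^2}$. Since $p$ is inert, Verschiebung
gives maps
\[
V:H_\sigma\to H_{\bar\sigma}^{(p)}
\]
over $X_\kappa$. They are horizontal for the Gauss--Manin connections, with image
$\omega_{\bar\sigma}^{(p)}$. If $\sigma$ is definite, one of $\omega_\sigma$ and
$\omega_{\bar\sigma}$ is zero. Then $V$ kills both, and $\cG_\sigma$ is
everywhere superspecial. If $\omega_\sigma$ has rank one, we get
\[
V_{\cL}:\cL_\sigma\to\cP_\sigma^{(p)},\qquad
V_{\cP}:\cP_\sigma\to\cL_\sigma^{(p)},\qquad
h_\sigma=V_{\cP}^{(p)}\circ V_{\cL}\in H^0(\bar X_\kappa,\cL_\sigma^{p^2-1}).
\]
Along $D$, the bundle $\cL_\sigma$ is the $\sigma$-component of the cotangent
space of the toric part, on which Verschiebung is bijective. So $h_\sigma$ and
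$V_{\cL}$ vanish nowhere on $D$.

We use the following local results from [5], [24] and [9, \S\S2.2--2.4].

\begin{theorem}\label{local}
Let $\cG$ be a principally polarized unitary $p$-divisible group of signature
$(2,1)$ over $\kappa$.

(i) It is supersingular if and only if $h=0$. It is superspecial if and only if
$V_{\cL}=0$, and if and only if $V_{\cP}=0$.

(ii) Its universal deformation in characteristic $p$ has base $\kappa[[u,v]]$.
If $\cG$ is supersingular but not superspecial, $h$ is a coordinate on this
base. If $\cG$ is superspecial, then in suitable coordinates and bases
\[
V_{\cL}={}^t(u,v),\qquad V_{\cP}=(u,v),\qquad h=u^{p+1}+v^{p+1}.
\]
\end{theorem}

\subsubsection{The superspecial points}

Fix a uniformizing $\sigma$, and drop it from the notation $\cL$, $\cP$, $H$,
$h$. Put $Z=\mathrm{div}(h)$.

\begin{proposition}\label{Z}
The divisor $Z$ is reduced, lies in $X_\kappa$, and satisfies $3Z\sim(p^2-1)K$.
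It has $(p^2-p+1)c_2(X)/3$ singular points, all ordinary of multiplicity $p+1$.
\end{proposition}

\begin{proof}
By (\ref{KS}) and Grothendieck--Messing theory, the completed local rings of
$X_\kappa$ are the universal deformation rings of the fibers of $\cG_\sigma$.
Theorem \ref{local} now gives everything except the number of singular points.
It also shows that these points are the zeros of the section $V_{\cL}$ of
$\cP^{(p)}\otimes\cL^{-1}$, and that the zeros are simple. Their number is
therefore
\[
c_2(\cP^{(p)}\otimes\cL^{-1})=p^2c_2(\cP)-p\,c_1(\cL)^2+c_1(\cL)^2 ,
\]
and we conclude by (\ref{chern}).
\end{proof}

\subsubsection{An intrinsic description of $Z$}

We denote by $\tilde B$ the normalization of a curve $B$.

\begin{proposition}\label{genus}
Let $B\subset X_\kappa$ be a complete integral curve, and let
$d=\deg(\cL|_{\tilde B})=K\cdot B/3$, a positive integer.

(i) If $B\subset Z$, then $(p-1)(2g(B)-2)=(p-2)d$. In particular $d\ge p-1$.

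(ii) If $B\not\subset Z$, then $2g(B)-2\ge d$.
\end{proposition}

\begin{proof}
(i) Let $s$ be the number of points of $\tilde B$ above singular points of $Z$.
Let $\cP_0\subset\cP|_{\tilde B}$ be the kernel of $V_{\cP}$, a line subbundle,
and let $e$ be its degree. As $h=0$ on $B$, we have maps
\[
V_{\cP}:\cP/\cP_0\to\cL^p,\qquad V_{\cL}:\cL\to\cP_0^p .
\]
By Theorem \ref{local}, both vanish exactly at the $s$ points, to order one.
Thus $pd-(d-e)=s=pe-d$, whence $(p-1)s=(p^2-p+1)d$. At a singular point each
branch of $Z$ meets $p$ other branches transversally, so adjunction gives
\[
2g(B)-2=(K+Z)\cdot B-ps=(p^2+2)d-ps=\frac{p-2}{p-1}\,d .
\]
It follows that $p-1$ divides $d$.

(ii) The image of the nonzero map $\cP\otimes\cL\to\Omega^1_{\tilde B}$ has the
form $(\cP/\mathcal N)\otimes\cL$ for a line subbundle $\mathcal N$. It suffices
to show that $\deg(\cP/\mathcal N)\ge0$. If this fails, then
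$\deg\mathcal N>d$, and for reasons of degree $V_{\cL}$ factors through
$\mathcal N^p$. The zero divisor of $V_{\cL}$ on $\tilde B$ has degree
$\mu=\sum_x\mathrm{mult}_xB$, summed over the singular points of $Z$. Hence
$p\deg\mathcal N=d+\mu$. On the other hand $(p+1)\mu\le Z\cdot B=(p^2-1)d$. This
yields $\deg\mathcal N\le d$, a contradiction.
\end{proof}

The components of $Z$ are therefore exactly the complete curves with
$d>2g(B)-2$, that is, with $K\cdot B>6(g(B)-1)$. This proves part (i) of the main
theorem. It also shows that \emph{$Z$ is the same for all uniformizing
$\sigma$}. From now on $\cL$, $\cP$ and $H$ refer to $\sigma=1$.

\subsection{Supersingular curves as complex geodesics}

\subsubsection{Horizontal subspaces}

Let $W$ be a vector bundle with a connection, $M\subset W$ a line subbundle, and
$B\subset X_\kappa$ an integral curve. We say that \emph{$M$ generates $W$ along
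$B$} if no proper horizontal subspace of $W\otimes\kappa(B)$ contains $M$.
Equivalently, the successive derivatives of a generator of $M$ span
$W\otimes\kappa(B)$. This can be tested over any finite separable extension of
$\kappa(B)$.

\begin{lemma}\label{geodesic}
Let $\omega_\sigma$ have rank one. If $\cG_\sigma$ is supersingular along $B$,
then $\cL_\sigma$ does not generate $H_\sigma$ along $B$.
\end{lemma}

\begin{proof}
Suppose that $V_{\cP}\ne0$ on $B$. Since $V$ maps $H_\sigma$ onto
$\cP_\sigma^{(p)}$, the horizontal map
$V^{(p)}\circ V:H_\sigma\to H_\sigma^{(p^2)}$ is nonzero on $B$. It kills
$\cL_\sigma$ because $h_\sigma=0$. If instead $V_{\cP}=0$ on $B$, then
$V_{\cL}=0$ by Theorem \ref{local}(i). In that case the nonzero horizontal map
$V$ already kills $\cL_\sigma$.
\end{proof}

\subsubsection{The conjugate Hodge bundles along $Z$}

By the lemma, $\cL$ fails to generate $H$ along every component of $Z$. The
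bundles indexed by $J$ behave in the opposite way.

\begin{proposition}\label{generate}
Let $(W,M)$ be one of the pairs
\[
(H_\sigma,\cL_\sigma),\qquad(\mathrm{Sym}^2H_\sigma,\cL_\sigma^2),\qquad
(H_\sigma\otimes H_\tau,\cL_\sigma\otimes\cL_\tau),
\]
where $\sigma\in J$ and, in the last case, $\tau\in J-\{\sigma\}$. After
inverting a nonzero element of $R$, the following holds for every $R\to\kappa$
with $p$ inert: $M$ generates $W$ along every component of $Z$.
\end{proposition}

\begin{proof}
\emph{Step 1: a closed condition over $R$.} Let $Y\to X_R$ be the
$\mathbb P^1$-bundle of planes $\Pi$ with $\cL\subset\Pi\subset H$. The
connection defines a map $T_{Y/R}\to\mathrm{Hom}(\Pi,H/\Pi)$. It is surjective:
vertical vectors map onto $\mathrm{Hom}(\Pi/\cL,H/\Pi)$, and $T_X$ maps onto
$\mathrm{Hom}(\cL,H/\Pi)$ by (\ref{KS}). Its kernel $\mathcal F$ is therefore a
line bundle, the \emph{geodesic foliation}.

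Pull $W$ back to $Y$, and let $W'\subset W$ be the smallest subsheaf of modules
which contains $M$ and is stable under $\nabla_{\mathcal F}$. Locally $W'$ is
spanned by the $\nabla_\xi^ke$ for $k\ge0$, where $\xi$ and $e$ generate
$\mathcal F$ and $M$. It is coherent. Let $\Sigma\subset Y$ be the support of
$W/W'$.

Let $B$ be a component of $Z$. By Lemma \ref{geodesic} and (\ref{KS}), the
smallest horizontal subspace of $H\otimes\kappa(B)$ containing $\cL$ is a plane.
This plane lifts the generic point of $B$ to $Y$. As the plane is horizontal, the
lift is tangent to $\mathcal F$. So the image of $W'$ in $W\otimes\kappa(B)$ is
the smallest horizontal subspace containing $M$. If $M$ does not generate $W$
along $B$, the lift therefore lies in $\Sigma$.

The next two steps take place over $\CC$ and follow the method of [13].

\emph{Step 2: $\Sigma_\CC\ne Y_\CC$.} Let $\mathcal U$ be the set of planes of
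signature $(1,1)$ in $\CC^3$. It is the complement of a closed ball in the dual
projective plane $\check{\mathbb P}^2$. Over $\mathfrak X$, the leaves of
$\mathcal F$ are the discs $\mathfrak X\cap\mathbb P(\Pi)$ for
$\Pi\in\mathcal U$, and $W$ is constant, with fiber $W_0$ say. At any point of
the leaf $\Pi$, the image of $W'$ is the subspace
\[
\varphi(\Pi)=\sum_{x\in\mathfrak X\cap\mathbb P(\Pi)}M_x\subset W_0 .
\]
If $\Sigma_\CC=Y_\CC$, the generic rank $r$ of $W'$ satisfies $0<r<\dim W_0$.
Then $\varphi$ is a $\Gamma$-equivariant meromorphic map from $\mathcal U$ to the
Grassmannian $\mathrm{Gr}(r,W_0)$. By the Hartogs--Levi theorem, meromorphic
functions on $\mathcal U$ extend to $\check{\mathbb P}^2$, so $\varphi$ is
rational. Its graph is stable under $\Gamma$, hence under $\bG(\CC)$. The subgroup
$\prod_{\sigma\in J}SL(\VV_\sigma)$ acts trivially on $\check{\mathbb P}^2$, so it
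preserves $\varphi(\Pi)$ for general $\Pi$. But this subgroup acts irreducibly on
$W_0$, a contradiction.

\emph{Step 3: $\dim\Sigma_\CC\le1$.} The description of $W'$ in Step 2 shows that
$\Sigma_\CC$ is a union of leaves, and none of them is dense. The leaves are
images of $SU(1,1)$-orbits in $\Gamma\backslash SU(2,1)$. By Ratner's theorem [19],
the closure of such an orbit is a finite volume orbit of a closed connected
subgroup containing $SU(1,1)$. The only proper such subgroups are $SU(1,1)$ and
$S(U(1,1)\times U(1))$. So if the leaf $\Pi$ is not dense, its stabilizer in
$\Gamma$ acts on it as a lattice. The plane $\Pi$ is then spanned by the two
isotropic eigenlines of a loxodromic element of $\Gamma$. Hence $\Sigma_\CC$
consists of countably many leaves, and has dimension at most one.

\emph{Step 4: conclusion.} By Step 3 and Chevalley's theorem we may localize $R$
so that the image of $\Sigma$ lies in a relative effective divisor
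$T\subset\bar X_R$. If $M$ does not generate $W$ along a component $B$ of $Z$, then
$B\subset T_\kappa$ by Step 1. Proposition \ref{genus}(i) gives
\[
3m(p-1)\le(mK-D)\cdot B\le(mK-D)\cdot T .
\]
The right side is independent of $p$. We invert the finitely many primes which
satisfy this inequality.
\end{proof}

\section{On the number of supersingular curves in the congruence tower}

For a component $B$ of $Z$, let $\Gamma_B\subset\widehat\Gamma$ be the image of
$\pi_1(\tilde B)$. The components above $B$ correspond to the connected components
of $\tilde B\times_XX(N)$. Therefore
\begin{equation}\label{count}
n(N)=\sum_B\big[\Gamma/\Gamma(N):\text{image of }\Gamma_B\big].
\end{equation}

\subsection{Arithmetic lattices}

\begin{lemma}\label{finite}
If $A$ is supersingular along $B$, then $\Gamma_B$ is finite, and it injects into
$\Gamma/\Gamma(N)$ for every $N\ge3$ prime to $p$.
\end{lemma}

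\begin{proof}
Over a finite extension of $\kappa(B)$, the abelian variety $A$ is isogenous to a
power $A_0$ of a supersingular elliptic curve over $\kappa$ [18, Theorem 4.2]. The
Galois action on the Tate modules therefore factors through a finite subgroup of
$(\mathrm{End}(A_0)\otimes\QQ)^\times$. This subgroup acts faithfully on each
$\ell$-adic Tate module, hence on $A[N]$ by Minkowski's lemma.
\end{proof}

Suppose that $\Gamma$ is arithmetic. By (\ref{vinberg}), every pair
$\{\sigma,\bar\sigma\}$ is either definite or has a uniformizing member. In the
first case $\cG_\sigma$ is supersingular everywhere. In the second it is
supersingular along $Z$, by the remark after Proposition \ref{genus}. Thus $A$ is
supersingular along $Z$. For $N\ge3$, Lemma \ref{finite} and (\ref{count}) give
\[
\frac{n(N)}{c_2(X(N))}=\frac{1}{c_2(X)}\sum_B\frac1{|\Gamma_B|} .
\]
This is part (ii) of the main theorem.

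\subsection{Non-arithmetic lattices}

Assume now that $J\neq\emptyset$, and fix a component $B$ of $Z$.

\subsubsection{Endomorphisms of $A$ along $B$}

Fix $\ell\ne p$ and an isomorphism $\CC\simeq\bar\QQ_\ell$, through which we view
the $\VV_\sigma$ as $\ell$-adic representations. Choose a connected finite \'etale
cover $C\to\tilde B$ whose algebraic monodromy group $G^{\mathrm{geo}}$ on
$\bigoplus_\sigma\VV_\sigma$ is connected. Then
$G^{\mathrm{geo}}\subset\bG_{\bar\QQ_\ell}$. Descend $C$ and $A$, with their
structures, to a curve $C_0/\FF_q$. Enlarging $q$, we may assume that $C_0$ has a
rational point and that its algebraic monodromy group $G^{\mathrm{ar}}$ is
connected.

Let $\mathcal E=\mathrm{End}(A/C_0)\otimes\QQ$. By Zarhin's theorem [25], the group
$G^{\mathrm{ar}}$ is reductive and its commutant is
$\mathcal E\otimes\bar\QQ_\ell$. Hence
\[
m(\sigma,\tau)=\dim\mathrm{Hom}_{G^{\mathrm{ar}}}(\VV_\sigma,\VV_\tau)
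\]
is the multiplicity of the character $(\sigma,\tau)$ in the $E\otimes_\QQ E$-module
$\mathcal E$. In particular,
\begin{equation}\label{galois}
m(\gamma\sigma,\gamma\tau)=m(\sigma,\tau)\qquad(\gamma\in\mathrm{Gal}(E/\QQ)).
\end{equation}
Thanks to this symmetry it is enough to study $\sigma\in J$, where Proposition
\ref{generate} applies.

\begin{lemma}\label{endo}
Let $\sigma\in J$. Then $m(\sigma,\sigma)=1$, and $m(\sigma,\tau)=0$ for all
$\tau\in I\cup\bar I$ different from $\sigma$.
\end{lemma}

\begin{proof}
Evaluate the Dieudonn\'e crystal of $A$ on a smooth formal lift to $W(\kappa)$ of
an affine open subset of $C$. We get locally free modules with connection
$\bH_\tau$ lifting the $H_\tau$, and Frobenius interchanges the indices $\tau$ and
$\bar\tau$. The algebra $\mathcal E\otimes\QQ_p$ acts faithfully on
$\bigoplus\bH_\tau[1/p]$. It has a summand $\mathcal E(\sigma,\tau)$, of dimension
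$m(\sigma,\tau)$ over $\QQ_{p^2}$, whose elements act as pairs $u=(u',u'')$ of
horizontal maps
\[
u':\bH_\sigma[1/p]\to\bH_\tau[1/p],\qquad
u'':\bH_{\bar\sigma}[1/p]\to\bH_{\bar\tau}[1/p]
\]
commuting with Frobenius.

Given $u\ne0$, multiply it by a power of $p$ so that both maps are integral and
their reductions $\bar u'$, $\bar u''$ are not both zero. The reductions are
horizontal. They respect the Hodge bundles, because $\omega^{(p)}$ is the kernel of
Frobenius modulo $p$. In each case below we use them to contradict Proposition
\ref{generate}.

Suppose that $m(\sigma,\sigma)>1$. The traces of $u'$ and $u''$ are constants, and
by compatibility with Frobenius they are conjugate elements of $\QQ_{p^2}$.
Subtracting a scalar, we find $u\ne0$ with both traces zero. Then $\bar u'$ or the
transpose of $\bar u''$ is a nonzero horizontal endomorphism $t$ of $H_\sigma$
preserving $\cL_\sigma$. It has trace zero, so it is not a scalar, as $p>3$. Its
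characteristic polynomial is the reduction of one with constant coefficients. So
$t$ acts on $\cL_\sigma$ by some $a\in\kappa$, and $\ker(t-a)$ is a proper
horizontal subspace containing $\cL_\sigma$. This contradiction proves that
$m(\sigma,\sigma)=1$. By (\ref{galois}), every $\VV_\tau$ is now irreducible under
$G^{\mathrm{ar}}$.

Suppose next that $m(\sigma,\tau)\ne0$ with $\tau\ne\sigma$. Then
$\VV_\sigma\simeq\VV_\tau$ under $G^{\mathrm{ar}}$. Hence $\mathcal E(\sigma,\tau)$
and $\mathcal E(\tau,\sigma)$ are lines whose product is nonzero, since these
properties can be checked in $\mathcal E\otimes\bar\QQ$. A nonzero
$u\in\mathcal E(\sigma,\tau)$ is therefore an isomorphism of $F$-isocrystals. There
are three cases.

(a) \emph{$\tau$ is definite, or $\tau\in\{1,\bar1\}$.} Then $\cG_\tau$ is
supersingular along $B$, and hence so is $\cG_\sigma$. By Lemma \ref{geodesic},
$\cL_\sigma$ does not generate $H_\sigma$.

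(b) \emph{$\tau\in J$.} The map $\bar u':H_\sigma\to H_\tau$ takes $\cL_\sigma$ into
$\cL_\tau$, and the transpose of $\bar u''$ takes $\cL_\tau$ into $\cL_\sigma$.
Interchanging $\sigma$ and $\tau$ if necessary, we have a nonzero horizontal map
$t:H_\sigma\to H_\tau$ with $t(\cL_\sigma)\subset\cL_\tau$. Then
\[
H_\sigma\otimes H_\tau\to{\textstyle\bigwedge^2}H_\tau,\qquad
x\otimes y\mapsto t(x)\wedge y
\]
is nonzero and horizontal, and it kills $\cL_\sigma\otimes\cL_\tau$.

(c) \emph{$\tau=\bar\rho$ with $\rho\in J$.} Here $\bar u'':H_\sigma^\vee\to H_\rho$
takes $\cP_\sigma$ into $\cL_\rho$. Suppose it is nonzero. If it kills $\cP_\sigma$,
then $\cP_\sigma$ is its kernel, so $\cL_\sigma=\cP_\sigma^\perp$ is horizontal. If
it does not, its image is a horizontal subspace of dimension at most two containing
$\cL_\rho$. Both are impossible.

Hence $\bar u'\ne0$. It is a horizontal bilinear form on $H_\sigma\times H_\rho$
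which vanishes on $\cL_\sigma\otimes\cL_\rho$, and this is impossible if
$\rho\ne\sigma$. If $\rho=\sigma$, the Rosati involution acts linearly on the line
$\mathcal E(\sigma,\bar\sigma)$, transposing the form $u'$ up to sign. So $u'$ is
symmetric or alternating. Being nondegenerate of odd rank, it is symmetric. Then
$\bar u'$ is a nonzero horizontal linear form on $\mathrm{Sym}^2H_\sigma$ which kills
$\cL_\sigma^2$. This is the last contradiction.
\end{proof}

\subsubsection{The monodromy of $B$}

We need one more consequence of $p$ being inert.

\begin{lemma}\label{det}
Let $y$ be a point defined over a field with $Q$ elements, and $F_y$ the Frobenius
of $A_y$. For every $\sigma$, the number $Q^{-3/2}\det(F_y\mid\VV_\sigma)$ is a root
of unity.
\end{lemma}

\begin{proof}
The determinant is $\sigma(\delta)$, where $\delta\in\cO_E$ is the determinant of
$F_y$ over $E$. It satisfies $\delta\bar\delta=Q^3$. Complex conjugation fixes every
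prime of $E$ above $p$, so $\delta^2/Q^3=\delta/\bar\delta$ is a unit. All its
conjugates have absolute value one, so it is a root of unity.
\end{proof}

\begin{theorem}\label{open}
If $\Gamma$ is not arithmetic, then $\Gamma_B$ is open in $\widehat\Gamma$ for every
component $B$ of $Z$.
\end{theorem}

\begin{proof}
We first show that $G^{\mathrm{geo}}=\bG_{\bar\QQ_\ell}$. Every $\VV_\sigma$ is
irreducible under the connected reductive group $G^{\mathrm{ar}}$, hence under its
derived group. The latter lies in $G^{\mathrm{geo}}$, so $\VV_\sigma$ is irreducible
under $G^{\mathrm{geo}}$.

Suppose that $\VV_\sigma\simeq\VV_\tau$ under $G^{\mathrm{geo}}$. Frobenius acts on
the line of such isomorphisms by a scalar whose cube is a ratio of two determinants.
By Lemma \ref{det} this scalar is a root of unity, and it equals $1$ because
$G^{\mathrm{ar}}$ is connected. Thus $\VV_\sigma$ and $\VV_\tau$ are isomorphic under
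$G^{\mathrm{geo}}$ if and only if $m(\sigma,\tau)\ne0$.

We claim that they are then isomorphic under $\bG$. Both conditions are invariant
under $\mathrm{Gal}(E/\QQ)$, so we may assume that $\sigma\in J$. Replacing $\VV_\tau$
by an isomorphic $\bG$-module, we may also assume that $\tau\in I\cup\bar I$. Lemma
\ref{endo} then gives $\tau=\sigma$, which proves the claim.

A connected irreducible subgroup of $SL_3$ is $SL_3$ or $SO_3$. The claim, applied to
$\tau=\bar\sigma$, shows that $G^{\mathrm{geo}}$ maps onto each $SL(\VV_\sigma)$. It
also shows that the $\VV_\sigma$ for $\sigma\in I$ are pairwise neither isomorphic nor
dual. The lemma of Goursat--Kolchin--Ribet gives
$G^{\mathrm{geo}}=\bG_{\bar\QQ_\ell}$.

Now let $\ell$ vary. Replace $\tilde B$ by the finite \'etale cover defined by the
subgroup $\Gamma\cap\bG(\QQ)$. For each $\ell\ne p$, the $\ell$-adic image is then a
compact Zariski dense subgroup of the semisimple group $\bG(\QQ_\ell)$, so it is open.

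We use two general theorems on the geometric monodromy of a smooth proper family. By
[6, Theorems 1.1 and 1.2], after a finite \'etale cover and for almost all $\ell$, the
$\ell$-adic image pulls back to a hyperspecial subgroup of the simply connected cover
of its Zariski closure. As $\bG$ is simply connected, our image is then a maximal
compact subgroup. It therefore equals the stabilizer $\bG(\ZZ_\ell)$ of
$\VV\otimes\ZZ_\ell$. By the main theorem of [3], the prime-to-$p$ adelic image is open
in the product of the $\ell$-adic images. So it is open in
$\prod_{\ell\ne p}\bG(\ZZ_\ell)$, a group which contains a subgroup of finite index of
$\widehat\Gamma$.
\end{proof}

By (\ref{count}) we get $n(N)\le\sum_B[\widehat\Gamma:\Gamma_B]<\infty$. This proves
part (iii), and completes the proof of the main theorem. The argument gives no explicit
bound, and we do not know whether $Z$ is irreducible for large $p$ when $\Gamma$ is not
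arithmetic.

\subsection{Two corollaries}

\begin{corollary}\label{points}
The lattice $\Gamma$ is arithmetic if and only if $A$ has infinitely many supersingular
fibers over $X_\kappa$.
\end{corollary}

\begin{proof}
The supersingular fibers lie over a closed subset of $Z$. For arithmetic $\Gamma$ we saw
that this subset is all of $Z$. Otherwise it contains no component of $Z$, by Lemma
\ref{finite} and Theorem \ref{open}.
\end{proof}

Let $X$ be compact, and fix $\ell\ne p$ and a singular point $x$ of $Z$. Descend
$X_\kappa$ and $A$, with their structures, to a field $\FF_q$ over which $x$ and the
branches of $Z$ through $x$ are rational. If $A_x$ is supersingular, enlarge $q$ so that
its Frobenius is an integer. Let $X_m$ be the model of $X(\ell^m)_\kappa$ over $\FF_q$
which has a rational point above $x$. Let $\rho_m$ be the rank of its group of
$\FF_q$-rational divisors modulo numerical equivalence.

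\begin{corollary}\label{picard}
If $\Gamma$ is arithmetic, then $\liminf\rho_m/c_2(X_m)>0$. Otherwise
$\lim\rho_m/c_2(X_m)=0$.
\end{corollary}

\begin{proof}
Put $G_m=\Gamma/\Gamma(\ell^m)$. For $y\in X(\FF_{q^j})$, the fiber of $X_m$ over $y$ can
be identified with $G_m$ in such a way that Frobenius acts by $g\mapsto F_ygF_x^{-j}$.

Let $\Gamma$ be arithmetic, and let $B$ be a component of $Z$ through $x$. All the points
above $x$ are rational, and hence so are all the components above $B$. There are at least
$|G_m|/|\Gamma_B|$ of them. Form the matrix of their intersection numbers with all the
components above $Z$. No row is zero, because $Z$ is ample. Each column has a bounded
number of nonzero entries, because the components have bounded degree over their images in
$Z$. So the rank of the matrix is at least a positive constant times $|G_m|$.

Let $\Gamma$ be non-arithmetic, and let $c$ be the number of supersingular fibers of $A$,
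which is finite by Corollary \ref{points}. As $m\to\infty$, the proportion of rational
points above $y$ tends to the Haar measure of $\{g:g^{-1}F_yg=F_x^j\}$ in the $\ell$-adic
closure of $\Gamma$. This measure is zero unless $F_y$ commutes with $\bG$. In that case
$F_y$ is a scalar on each $\VV_\sigma$, and $A_y$ is supersingular by Lemma \ref{det}.
Therefore
\[
\limsup_m|X_m(\FF_{q^j})|/|G_m|\le c\qquad(j\ge1).
\]
By [7] we have $b_1(X_m)=b_3(X_m)=o(|G_m|)$. Write the eigenvalues of Frobenius on $H^2$ as
$qe^{i\theta}$. The trace formula gives
$\limsup_m|\sum_\theta e^{ij\theta}|/|G_m|\le cq^{-j}$. Since $\rho_m$ is at most the
multiplicity of $\theta=0$, for every $k\ge1$ we have
\[
k\rho_m\le\sum_\theta\frac1k\Big|\sum_{j=0}^{k-1}e^{ij\theta}\Big|^2
\le b_2(X_m)+2\sum_{j=1}^{k-1}\Big|\sum_\theta e^{ij\theta}\Big| .
\]
Hence $\limsup\rho_m/|G_m|\le(c_2(X)+2c)/k$, and we let $k$ tend to infinity.
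\end{proof}

\bigskip

\noindent\textbf{Bibliography}
\medskip

\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

[1] U. Bader, D. Fisher, N. Miller, M. Stover: Arithmeticity, superrigidity and totally
geodesic submanifolds of complex hyperbolic manifolds, Invent. Math. \textbf{233} (2023).

[2] G. Baldi, E. Ullmo: Special subvarieties of non-arithmetic ball quotients and Hodge
theory, Ann. of Math. \textbf{197} (2023).

[3] G. B\"ockle, W. Gajda, S. Petersen: Independence of $\ell$-adic representations of
geometric Galois groups, J. Reine Angew. Math. \textbf{736} (2018).

[4] G. Bogo, Y. Li: Partial Hasse invariants for genus zero curves in Hilbert modular
varieties, \emph{preprint}, arXiv:2601.16929.

[5] O. B\"ultel, T. Wedhorn: Congruence relations for Shimura varieties associated to some
unitary groups, J. Inst. Math. Jussieu \textbf{5} (2006).

[6] A. Cadoret, C.-Y. Hui, A. Tamagawa: Geometric monodromy -- semisimplicity and
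maximality, Ann. of Math. \textbf{186} (2017).

[7] D. DeGeorge, N. Wallach: Limit formulas for multiplicities in
$L^2(\Gamma\backslash G)$, Ann. of Math. \textbf{107} (1978).

[8] P. Deligne, G. D. Mostow: Monodromy of hypergeometric functions and non-lattice
integral monodromy, Publ. Math. IH\'ES \textbf{63} (1986).

[9] E. de Shalit, E. Z. Goren: Supersingular curves on Picard modular surfaces modulo an
inert prime, arXiv:1607.04170.

[10] H. Esnault, M. Groechenig: Cohomologically rigid local systems and integrality,
Selecta Math. \textbf{24} (2018).

[11] G. Faltings, C.-L. Chai: \emph{Degeneration of abelian varieties}, Springer, 1990.

[12] X. He, R. Zhou, Y. Zhu: Stabilizers of irreducible components of affine
Deligne--Lusztig varieties, arXiv:2109.02594.

[13] T. Hu, R. Zhang: Quantitative finiteness for maximal complex totally geodesic
submanifolds of non-arithmetic ball quotients, \emph{preprint}, arXiv:2611.03514.

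[14] Y. Ihara: On modular curves over finite fields, \emph{in: Discrete subgroups of Lie
groups and applications to moduli}, Oxford University Press, 1975.

[15] A. Langer, C. Simpson: Rank 3 rigid representations of projective fundamental groups,
Compos. Math. \textbf{154} (2018); arXiv:1604.03252.

[16] T. Mochizuki: \emph{Kobayashi--Hitchin correspondence for tame harmonic bundles and an
application}, Ast\'erisque \textbf{309}, 2006.

[17] N. Mok: Projective algebraicity of minimal compactifications of complex-hyperbolic
space forms of finite volume, \emph{in: Perspectives in analysis, geometry, and topology},
Progr. Math. \textbf{296}, Birkh\"auser, 2012.

[18] F. Oort: Subvarieties of moduli spaces, Invent. Math. \textbf{24} (1974).

[19] M. Ratner: Raghunathan's topological conjecture and distributions of unipotent flows,
Duke Math. J. \textbf{63} (1991).

[20] W. Schmid: Variation of Hodge structure: the singularities of the period mapping,
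Invent. Math. \textbf{22} (1973).

[21] C. Simpson: Higgs bundles and local systems, Publ. Math. IH\'ES \textbf{75} (1992).

[22] D. Urbanik, Z. Yang: Arithmetic deformation of line bundles, \emph{preprint},
arXiv:2310.08652.

[23] D. Urbanik, Z. Yang: Special loci in the moduli of curves, \emph{preprint},
arXiv:2610.08382.

[24] I. Vollaard: The supersingular locus of the Shimura variety for $GU(1,s)$, Canad. J.
Math. \textbf{62} (2010).

[25] Yu. G. Zarhin: Endomorphisms of abelian varieties over fields of finite characteristic,
Math. USSR Izv. \textbf{9} (1975); Abelian varieties in characteristic $p$, Math. Notes
\textbf{19} (1976).

\endgroup

\end{document}
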